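\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Smoothness of $C^1$ conjugacies]{Smoothness of $C^1$ conjugacies between irreducible Anosov diffeomorphisms}
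\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a $C^\infty$ Anosov diffeomorphism that is topologically conjugate to a hyperbolic toral automorphism with irreducible characteristic polynomial. We prove that every $C^1$ diffeomorphism conjugating $f$ to a $C^\infty$ diffeomorphism is $C^\infty$. Neither map has to be linear or close to linear. Nothing is assumed about the dimension, the Lyapunov spectrum, dominated splittings or invariant volume.

In particular, the conclusion holds for every Anosov diffeomorphism of codimension one.

The proof carries over to the conjugacy equation a principle found by Z.~J.~Wang for twisted cohomological equations on semisimple groups: regularity has to be tested only in the fastest direction. Normal forms and semialgebraic geometry take the place of representation theory.
\end{abstract}

\maketitle

\section{Introduction}

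\subsection{Irreducible Anosov diffeomorphisms}
Let $f$ be an Anosov diffeomorphism of a closed connected manifold $M$. We call $f$ \emph{irreducible} if there are a homeomorphism $\phi:\TT^d\to M$ and a hyperbolic matrix $L\in GL(d,\ZZ)$, with characteristic polynomial irreducible over $\mathbb Q$, such that $f\circ\phi=\phi\circ L$. There are two main classes of examples:
\begin{itemize}
\item all Anosov diffeomorphisms of $\TT^d$ whose action on $H_1(\TT^d,\ZZ)$ has irreducible characteristic polynomial \cite{Fr}, \cite{Ma};

\smallskip
\item all Anosov diffeomorphisms of codimension one, that is, with one-dimensional stable or unstable bundle (see Section \ref{sec:cor}).
\end{itemize}
The condition is topological. It gives no control of the derivative of $f$.

\subsection{Motivation and results}
Suppose that two $C^\infty$ Anosov diffeomorphisms satisfy
\begin{align}\label{eq:conj}
h\circ f=g\circ h
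\end{align}
for a homeomorphism $h$. The smooth classification problem has two parts. The first is to decide when $h$ is a $C^1$ diffeomorphism. The second, the \emph{bootstrap problem}, is to decide whether $h$ is then $C^\infty$.

De la Llave \cite{L92} found conjugacies on $\TT^4$ that are $C^k$ but not $C^{k+1}$. His examples are skew products, so they are reducible. Gogolev conjectured that there is no such loss of regularity for pairs of diffeomorphisms near an irreducible automorphism with simple real spectrum \cite[Conjecture 2]{G08}. In \cite{G17} he singled out the smooth rigidity of nonlinear Anosov diffeomorphisms, local and global, as an open problem.

We solve the bootstrap problem for all irreducible Anosov diffeomorphisms: \emph{if $h$ is a $C^1$ diffeomorphism, then it is $C^\infty$}. In this class the smooth classification therefore coincides with the $C^1$ classification. The first part of the classification problem is not treated here.

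\subsection{History and method}
The bootstrap is classical in dimension two \cite{L87}, \cite{MM}, \cite{L92} and for conformal systems \cite{L02}, \cite{KS03}. Beyond these cases, most of the progress concerns linear $g$. Gogolev \cite{G17} treated $\TT^3$. Kalinin, Sadovskaya and Wang treated perturbations in all dimensions \cite{KSW1}, and then proved that every $C^1$ conjugacy to a very weakly irreducible hyperbolic automorphism is $C^\infty$ \cite{KSW2}. That theorem is the closest to ours. It covers some reducible automorphisms, which we do not. Its proof differentiates along fast foliations, and it depends on the linear model for a continuous Lyapunov splitting and for a Diophantine estimate.

For two nonlinear maps, the local theorems of \cite{GG}, \cite{G08} and \cite{MP} derive $C^{1+\text{H\"older}}$ regularity from periodic data. Gogolev and Rodriguez Hertz reached $C^\infty$ with the help of a conformal periodic point \cite{GRH1}, or of a symplectic form and pinching \cite{GRH2}. We know of no earlier bootstrap for nonlinear pairs that is free of hypotheses on the derivative.

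Our starting point is Wang's study \cite{W} of the twisted equation $(X+m)\varphi=\psi$ in unitary representations of semisimple groups. Let $y_0$ be the largest eigenvalue of $\mathrm{ad}_X$. She shows that, for smooth $\psi$, a solution with $m/y_0$ derivatives along a single eigenvector for $y_0$ is smooth. Regularity in this one direction removes the obstruction in a subgroup $\RR\ltimes\RR$. The Howe--Moore theorem carries the conclusion to the slower directions, and elliptic regularity puts the directions together.

Equation \eqref{eq:conj} is a nonlinear twisted equation whose twists are the Lyapunov exponents. None of them exceeds the largest one, so the threshold $m/y_0$ is at most $1$. This suggests that $C^1$ should be enough, and we follow the same three steps. The subgroup $\RR\ltimes\RR$ is replaced by the dilations and the fastest translations in normal coordinates on a typical unstable leaf. Elliptic regularity is replaced by Journ\'e's theorem. Most of the work goes into a replacement for the Howe--Moore theorem, since there is no representation to decompose. We show that the foliation generated by the smooth symmetries of the graph of $h$ has a nonzero period in $\ZZ^d$. Irreducibility then forces this foliation to have a single leaf.

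The difficulty is that normal coordinates are controlled only along typical orbits, while a period must be verified at every point. We handle the other orbits by semialgebraic approximation at exponentially small scales, an idea due to Yomdin \cite{Y}. Lemma \ref{le:sheet} is in the spirit of the Bernstein inequalities for algebraic functions \cite{RY}. Our symmetries are a counterpart, for vector fields, of the matching functions of \cite{GRH1}. Producing an additional symmetry from two nearby orbits goes back to Ratner \cite{R}; see \cite{BEFR} for its use with normal forms.

\section{Statement of results}
Throughout, $M$ and $M'$ are closed connected smooth manifolds, and smooth means $C^\infty$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Results for the conjugacy equation}
\begin{theorem}\label{th:main}
Let $f:M\to M$ be a smooth irreducible Anosov diffeomorphism and let $g:M'\to M'$ be a smooth diffeomorphism. If $h:M\to M'$ is a $C^1$ diffeomorphism with $h\circ f=g\circ h$, then $h$ is a $C^\infty$ diffeomorphism.
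\end{theorem}

By de la Llave's examples, the word ``irreducible'' cannot be deleted.

\subsection{Results for codimension one and for centralizers}
\begin{corollary}\label{cor:codim}
Every $C^1$ diffeomorphism that conjugates two smooth Anosov diffeomorphisms of codimension one is smooth.
\end{corollary}

\begin{corollary}\label{cor:cent}
Every $C^1$ diffeomorphism that commutes with a smooth irreducible Anosov diffeomorphism is smooth.
\end{corollary}

\section{Preliminaries on normal forms and semialgebraic sets}
From now on $f,g,h$ are as in Theorem \ref{th:main}. Then $g$ is Anosov, and $h$ maps unstable leaves to unstable leaves. Let $u$ be their dimension.

\subsection{Unstable leaves and translations}
Choose Riemannian metrics and $\gamma>0$ such that $Df|_{E^s}$, $Df^{-1}|_{E^u}$ and their analogues for $g$ have norm at most $e^{-\gamma}$. Let $D(p,t)$ be the ball of radius $t$ about $p$ in $W^u(p)$. The leaves are uniformly smooth. The leafwise derivatives of $f^{-n}$ and $g^{-n}$ of any given order are bounded independently of $n\geq0$.

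Fix $\varrho>0$ so small that the discs $D(p,10\varrho)$ are embedded and almost flat. Suppose a disc lies within a small distance $\tau$ of a larger one. Then the nearest point projection from the first to the second has bounded derivatives of all orders. By interpolation, it is $O(\tau^{1/2})$-close to the inclusion in $C^1$.

Write $\RR^d=E^s_L\oplus E^u_L$, and $v=v^s+v^u$ accordingly. For $x\in M$ put
\[
x+v=\phi(\phi^{-1}(x)+v).
\]
Then $W^u(x)=x+E^u_L$, $W^s(x)=x+E^s_L$ and $f(x+v)=fx+Lv$. For $s\in E^s_L$ let $\norm{s}$ be the supremum over $x$ of the distance from $x$ to $x+s$ in $W^s(x)$. Then $\norm{Ls}\leq e^{-\gamma}\norm{s}$, and $\norm{s}\to0$ as $s\to0$. For $k\in\ZZ^d$ the homeomorphism
\[
T_kx=x+k^u=x-k^s
\]
preserves every unstable leaf, and $fT_k=T_{Lk}f$. Both $E^s_L$ and $E^u_L$ are dense in $\TT^d$. In particular, the vectors $k^u$ are dense in $E^u_L$.

Let $\mu$ be the SRB measure of $f$ \cite{Bo}. It is mixing, and its conditional measures on unstable leaves are equivalent to volume. Hence every invariant set of full measure contains an invariant set $X$ of full measure such that, for $x\in X$, almost every point of $W^u(x)$ lies in $X$. We call the points of such a set \emph{typical}, and we shrink the set when necessary. Typical points are dense in a typical leaf.

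\subsection{Normal forms}
Let $0<\chi_1<\dots<\chi_\ell$ be the positive Lyapunov exponents of $(f,\mu)$. Those of $(g,h_*\mu)$ are the same, with the same multiplicities. Let $\VV=V_1\oplus\dots\oplus V_\ell$ be a Euclidean space in which $\dim V_i$ is the multiplicity of $\chi_i$. We write $V_{\geq i}$ and $V_{<i}$ for the partial sums, and $B_t$ for the ball of radius $t$ about $0$.

Give the coordinates on $V_i$ the \emph{weight} $\chi_i$, and let $\delta_t$ be the dilation that acts on $V_i$ by $e^{t\chi_i}$. A monomial vector field with values in $V_j$ has the weight of its coefficient minus $\chi_j$. We use the same terms on $\XX=\VV\times\VV$.

The \emph{sub-resonance group} $\cS$ consists of the maps $Q:\VV\to\VV$ with components
\[
Q_j(z)=A_jz_j+q_j(z_1,\dots,z_{j-1}),\qquad A_j\in GL(V_j),
\]
where $q_j$ is a polynomial whose monomials have weight at most $\chi_j$. Constant terms are allowed. The map $\gr Q=(A_1,\dots,A_\ell)$ is a homomorphism.

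\begin{theorem}[{\cite[Theorem 2.5]{KS17}}, applied to $f^{-1}$]\label{th:nf}
There is a measurable family of smooth diffeomorphisms $\theta_x:\VV\to W^u(x)$, defined for typical $x$, such that:
\begin{enumerate}
\item $\theta_x(0)=x$, and $D_0\theta_x$ maps $V_i$ isometrically onto the $i$-th Oseledets space;
\item $P_x=\theta_{fx}^{-1}f\theta_x$ belongs to $\cS$;
\item $\theta_y^{-1}\theta_x$ belongs to $\cS$ for typical $y\in W^u(x)$.
\end{enumerate}
\end{theorem}

Let $\theta'_x:\VV\to W^u_g(hx)$ and $P'_x$ be the corresponding objects for $g$. For $n\in\ZZ$ put $P^n_x=\theta_{f^nx}^{-1}f^n\theta_x$ and $\hat P_x^n=P_x^n\times P_x'^n$. A \emph{Lusin set} is a compact set of typical points, of positive measure, on which $\theta_x$ and $\theta'_x$ depend continuously on $x$ in $C^\infty_{\mathrm{loc}}$.

\begin{lemma}\label{le:grading}
The charts can be chosen so that the following hold at typical points.
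\begin{enumerate}
\item $P_x$ and $P'_x$ commute with the dilations.
\item If $n\to\pm\infty$ while $f^nx$ stays in a Lusin set, then $P^n_x=\delta_nU_n$, where the coefficients of $U_n^{\pm1}$ are at most $e^{o(|n|)}$. The same holds for $P_x'^n$.
\item A measurable $\hat P$-invariant family of spaces of polynomials, or of polynomial vector fields, on $\XX$ of bounded weight is invariant under the dilations.
\item Let $K_x\subset\VV$ be a measurable family of closed sets with $P_xK_x=K_{fx}$. If $0\notin K_x$ almost everywhere, then $K_x=\emptyset$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cP^{\leq\lambda}_x$ be the space of functions on $W^u(x)$ that are polynomials of weight at most $\lambda$ in the chart $\theta_x$. Taking jets of high order at $x$ makes it an invariant subbundle of a continuous cocycle, on which $f$ acts by push-forward. So the Oseledets theorem applies.

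On $\cP^{\leq\lambda}/\cP^{<\lambda}$ the action is triangular with respect to the ordinary degree. Its diagonal blocks are tensor products of duals of the restrictions of $Df$ to Oseledets spaces. Hence its only exponent is $-\lambda$. It follows that $\cP^{\leq\lambda}=\cP^{<\lambda}\oplus\cP^{(\lambda)}$, where $\cP^{(\lambda)}$ is the Oseledets space with exponent $-\lambda$. Comparing decay rates gives $\cP^{(\lambda)}\cP^{(\lambda')}\subset\cP^{(\lambda+\lambda')}$.

Replace each coordinate on $V_i$ by its component in $\cP^{(\chi_i)}$. This changes $\theta_x$ by an element $Q\in\cS$ with $Q(0)=0$ and $\gr Q=I$. In the new chart, $\cP^{(\lambda)}$ consists of the homogeneous polynomials of weight $\lambda$. This gives (1). It also gives (2), since the norms of jets and of coefficients are comparable on a Lusin set. Statement (3) holds because an invariant subbundle is the sum of its intersections with the Oseledets spaces.

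For (4), choose a Lusin set on which $\dist(0,K_x)\geq c$. If $z\in K_x$, then $P_x^{-n}z\in K_{f^{-n}x}$ tends to $0$ along the backward visits to this set. This is a contradiction.
\end{proof}

\subsection{Semialgebraic sets and Journ\'e's theorem}\label{sec:sa}
Semialgebraic sets have \emph{bounded complexity} if they are defined by a bounded number of polynomials of bounded degree in a bounded number of variables. First-order constructions preserve this property. We use the following facts; see \cite{BCR}, \cite{YC}, and for (S3) also \cite{Br}, \cite{LS}.
\begin{enumerate}
\item[(S1)] A semialgebraic set has the same dimension as its Zariski closure. A semialgebraic family of nonempty sets has a semialgebraic selection, with complexity bounded in terms of that of the family.
\item[(S2)] A subset of the unit ball of bounded complexity and measure at least $c$ contains a ball whose radius is bounded below.
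\item[(S3)] A Hausdorff limit of uniformly bounded compact semialgebraic sets of bounded complexity and dimension at most $n$ is semialgebraic of dimension at most $n$.
\item[(S4)] Let $Z$ be a smooth semialgebraic manifold, and let $A\subset Z\times\RR^b$ be semialgebraic with $\dim A\leq\dim Z$. Outside a closed semialgebraic subset of $Z$ of smaller dimension, $A$ is locally a finite union of graphs of smooth maps.
\end{enumerate}

\begin{theorem}[Journ\'e \cite{J}]\label{th:journe}
A function that is uniformly smooth along each of two transverse continuous foliations with uniformly smooth leaves is smooth.
\end{theorem}

\section{Explicit calculations in normal coordinates}
For typical $x$ put
\[
H_x=\theta_x'^{-1}h\theta_x,\qquad \Gamma_x=\{(z,H_xz):z\in\VV\}\subset\XX.
\]
The map $H_x$ is a $C^1$ diffeomorphism that fixes $0$. On a Lusin set it depends continuously on $x$ in $C^1_{\mathrm{loc}}$. A pair $G=(Q,Q')\in\cS^2$ acts on maps by $G\cdot H=Q'HQ^{-1}$. Equation \eqref{eq:conj} becomes
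\begin{align}\label{eq:H}
H_{f^nx}=\hat P_x^n\cdot H_x.
\end{align}
Moving the base point within a leaf also changes $H_x$ by an element of $\cS^2$. All objects constructed in this section can be chosen measurably in $x$.

\subsection{The fastest direction}
\begin{lemma}\label{le:top}
For typical $x$, the $j$-th component of $H_x(z)$ depends only on $z_1,\dots,z_j$. Moreover, there is $J_x\in GL(V_\ell)$ such that
\[
H_x(z+w)=H_x(z)+J_xw\qquad (z\in\VV,\ w\in V_\ell).
\]
\end{lemma}

\begin{proof}
Let $n\to\infty$ through the times at which $f^{-n}x$ lies in a Lusin set $\Lambda$. Suppose $z$ and $\tilde z$ have the same first $j$ components, where $j<\ell$. Then
\[
|P_x^{-n}z-P_x^{-n}\tilde z|\leq e^{-\chi_{j+1}n+o(n)}.
\]
By \eqref{eq:H}, the images of $H_xz$ and $H_x\tilde z$ under $P_x'^{-n}$ satisfy the same bound. If $H_xz$ and $H_x\tilde z$ first differed in a component $i\leq j$, these images would be at least $e^{-\chi_in-o(n)}$ apart. This proves the first claim.

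Let $J_x(z)\in GL(V_\ell)$ be the restriction of $DH_x(z)$ to $V_\ell$, and let $A_n$ be the last block of $\gr P_x^{-n}$. Put $O=J_x(0)^{-1}J_x(z)-I$. By \eqref{eq:H},
\[
A_nOA_n^{-1}=J_{f^{-n}x}(0)^{-1}J_{f^{-n}x}(P_x^{-n}z)-I\longrightarrow0.
\]
The endomorphisms with this property form a measurable invariant subbundle of $\mathrm{End}(V_\ell)$. Suppose that it is nonzero. All exponents of the conjugation cocycle vanish, so the logarithm of its Jacobian on this subbundle is a bounded function of mean zero. Its Birkhoff sums tend to $-\infty$ along the returns to $\Lambda$. But by Atkinson's recurrence theorem \cite{A}, almost every point of $\Lambda$ has infinitely many returns at which the sum lies in $(-1,1)$. Hence $O=0$, and $J_x(z)$ does not depend on $z$.
\end{proof}

\subsection{The Zariski closure of the graph}
\begin{lemma}\label{le:hull}
There is an integer $N$ such that, for typical $x$:
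\begin{enumerate}
\item no nonempty open subset of $\Gamma_x$ lies in a semialgebraic set of dimension less than $N$;
\item there is a polynomial submersion $\zeta_x:\XX\to\RR^{2u-N}$ that vanishes on $\Gamma_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the polynomials of weight at most $\lambda$ that vanish on a neighborhood of $0$ in $\Gamma_x$. They form a finite-dimensional space, so they vanish on a common neighborhood. Apply Lemma \ref{le:grading}(4) to the closure of the set of $z$ for which one of them is nonzero at $(z,H_xz)$. We find that they vanish on all of $\Gamma_x$. Since typical points are dense in the leaf, all nonempty open subsets of $\Gamma_x$ have the same Zariski closure $Z_x$. This variety is therefore irreducible. By ergodicity its dimension is a constant $N$, and (1) follows from (S1).

The differentials of the polynomials vanishing on $Z_x$ have rank $2u-N$ outside a proper subvariety of $Z_x$. So they have this rank on a nonempty open subset of $\Gamma_x$, which contains typical points. By ergodicity, the rank at the origin is $2u-N$. By Lemma \ref{le:grading}(3), we can choose $2u-N$ homogeneous polynomials that vanish on $Z_x$ and have independent differentials at $0$. By homogeneity their differentials are independent everywhere.
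\end{proof}

\subsection{Symmetries of the graph}
A \emph{symmetry} of $\Gamma_x$ is a smooth vector field on an open subset of $\XX$, of the form
\[
\hat Y(z,z')=\big(Y(z),\,Y'(z,z')\big),
\]
that is tangent to $\Gamma_x$. This means that $DH_x(z)Y(z)=Y'(z,H_xz)$. Note that $Y$ is not allowed to depend on $z'$.

\begin{lemma}\label{le:sym}
There is an integer $r\geq1$ with the following properties for typical $x$. Put $m=u-r$.
\begin{enumerate}
\item The values $Y(z)$ of the symmetries defined near $(z,H_xz)$ form the tangent space at $z$ of a smooth $r$-dimensional foliation $\cF$ of $\VV$. Translations by $V_\ell$ preserve each leaf.
\item The leaves of $\cF$ are the fibers of a smooth submersion $\pi_x:\VV\to\RR^m$.
\item There is a smooth map $\Psi_x:\XX\times\VV\to\VV$ such that $\Psi_x(z,H_xz,\tilde z)=H_x\tilde z$ whenever $\pi_xz=\pi_x\tilde z$.
\end{enumerate}
\end{lemma}

\begin{proof}
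Let $\fs_x$ be the space of polynomial symmetries all of whose monomials have negative weight. The flow of a symmetry preserves $\Gamma_x$, so $\fs_x$ is a Lie algebra. It is finite-dimensional, and its elements have complete polynomial flows because they lower the weight of every polynomial. The family $\fs_x$ is invariant under $\hat P$ and under changes of base point. By Lemma \ref{le:top} it contains the constant fields $(w,J_xw)$, $w\in V_\ell$.

Let $\hat Y$ be a symmetry defined near $0$. Write $\hat Y=\hat Y^-+\hat Y^+$, where $\hat Y^-$ is the part of the Taylor series with negative weight. We claim that $\hat Y^-\in\fs_x$.

By finite dimensionality, there are a Lusin set $\Lambda$ and a constant $C$ such that
\begin{align}\label{eq:defect}
\dist\big((X,X'),\fs_y\big)\leq C\sup_{|z|\leq C}|DH_y(z)X(z)-X'(z,H_yz)|
\end{align}
for all $y\in\Lambda$ and all fields $(X(z),X'(z,z'))$ of negative weight. Let $n\to\infty$ with $f^nx\in\Lambda$. By Taylor's theorem and Lemma \ref{le:grading}(2), the field $(\hat P_x^n)_*\hat Y^+$ is at most $e^{o(n)}$ on bounded sets. Since $(\hat P_x^n)_*\hat Y$ is a symmetry, \eqref{eq:defect} shows that $(\hat P_x^n)_*\hat Y^-$ is within $e^{o(n)}$ of $\fs_{f^nx}$. Pulling back contracts fields of negative weight exponentially. The claim follows.

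Let $r$ be the dimension of $\{Y(0):\hat Y\in\fs_x\}$. It is constant by ergodicity. By the claim, the values of all local symmetries span a space of dimension $r$ at every typical point of the leaf. By density, they span at most $r$ dimensions at every point. By Lemma \ref{le:grading}(3), we can choose homogeneous $\hat Y_1,\dots,\hat Y_r\in\fs_x$ with $Y_1(0),\dots,Y_r(0)$ independent. By homogeneity the $Y_i$ are independent everywhere. They span an involutive distribution, which proves (1).

Let $U$ be a dilation-invariant complement to the span of the $Y_i(0)$. Consider the map
\[
\RR^r\times U\to\VV,\qquad (t,a)\mapsto\exp\Big(\sum t_iY_i\Big)(a).
\]
It is a local diffeomorphism at $0$, and it intertwines two groups of expanding dilations. So it is a diffeomorphism. Write its inverse as $z\mapsto(t(z),\pi_x(z))$. The fibers of $\pi_x$ are connected open subsets of leaves, so they are the leaves. Finally, let $\Psi_x(z,z',\tilde z)$ be the second component of
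\[
\exp\Big(\sum t_i(\tilde z)\hat Y_i\Big)\exp\Big(-\sum t_i(z)\hat Y_i\Big)(z,z').\qedhere
\]
\end{proof}

By (1), $\cF$ defines a foliation of each typical unstable leaf. It is independent of the base point and invariant under $f$. Our goal is to prove that $m=0$. In that case $H_x=\Psi_x(0,0,\cdot)$ is smooth.

\subsection{Changes of coordinates that nearly preserve the graph}
The nonlinear and off-diagonal terms of a pair $G\in\cS^2$ may be large even when $\gr G$ is close to the identity. The next lemma shows that, if $G$ nearly preserves $\Gamma_x$, such terms come from symmetries.

\begin{lemma}\label{le:orbit}
Let $x$ be typical and $\eta>0$. There is an integer $q=q(x,\eta)$ with the following property. Suppose $G\in\cS^2$ fixes the origin, $|\gr G-I|\leq1/q$, and $|G\cdot H_x-H_x|\leq1/q$ on $B_q$. Then $G=G_1G_2$, where $G_1$ is $\eta$-close to the identity, $G_2\cdot H_x=H_x$, and the first component of $G_2$ preserves each leaf of $\cF$.
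\end{lemma}

\begin{proof}
Write $H=H_x$. Let $\mathbf N_i$ be the group of pairs of sub-resonance maps of $V_{\geq i}$ with $\gr=I$. It is a unipotent real algebraic group. For $a\in V_{<i}$ define the slice
\[
H^{i,a}:V_{\geq i}\to V_{\geq i},\qquad H^{i,a}(w)=H_{\geq i}(a+w).
\]
Let $\fs^{i,a}$ be the algebra of fields in $\mathrm{Lie}(\mathbf N_i)$ tangent to the graph of $H^{i,a}$, and put $S^{i,a}=\exp\fs^{i,a}$.

The dimension of $\fs^{i,a}$ is upper semicontinuous in $a$. By ergodicity it has the same value on all slices through typical points. It cannot be smaller on any slice, since typical points are dense. It cannot be larger, by Lemma \ref{le:grading}(4). Hence $\fs^{i,a}$ depends continuously on $a$. We prove the following statement by descending induction on $i$.

\smallskip
$(*_i)$ \emph{If $G_n\in\mathbf N_i$ fix the origin and $G_n\cdot H^{i,0}\to H^{i,0}$ locally uniformly, then $G_n$ tends to the identity coset in $\mathbf N_i/S^{i,0}$.}
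\smallskip

For $i=\ell$ each $G_n$ is the identity. Assume $(*_{i+1})$, and let $\mathbf M$ be the stabilizer of the origin in $\mathbf N_i$. Its elements do not change the $V_i$-coordinates. For $a\in V_i$, restricting the two components to the slices over $a$ and over $H_i(a)$ gives a homomorphism $\rho_a:\mathbf M\to\mathbf N_{i+1}$. By hypothesis,
\begin{align}\label{eq:slice}
\rho_a(G_n)\cdot H^{i+1,a}\longrightarrow H^{i+1,a},
\end{align}
uniformly for $a$ in any closed ball $B\subset V_i$ about $0$.

Since $H$ is $C^1$ and $\fs^{i+1,a}$ is continuous in $a$, differentiation at $X=0$ and compactness give $c>0$ such that
\begin{align}\label{eq:imm}
\sup_{B_{1/c}}\big|\exp(X)\cdot H^{i+1,a}-H^{i+1,a}\big|\geq c|X|
\end{align}
whenever $a\in B$, $X\perp\fs^{i+1,a}$ and $|X|\leq c$. We may take $c$ small. Consider the set of $a\in B$ for which $\rho_a(G_n)\in\exp(X)S^{i+1,a}$ with such an $X$. It is closed. On it, $X\to0$ uniformly as $n\to\infty$, by \eqref{eq:slice} and \eqref{eq:imm}. So for large $n$ it is also open in $B$. By $(*_{i+1})$ it contains $0$, and hence it equals $B$. Thus $\rho_a(G_n)$ tends to the identity coset in $\mathbf N_{i+1}/S^{i+1,a}$ for every $a\in V_i$.

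The subgroups $\rho_a^{-1}(S^{i+1,a})$ are algebraic. So their intersection $S'$ over all $a$ is already attained on finitely many points $a_1,\dots,a_p$. The group $S'$ is connected and preserves $H^{i,0}$, so $S'\subset S^{i,0}$. It is the stabilizer of the base point for the algebraic action of $\mathbf M$ on $\prod_j\mathbf N_{i+1}/S^{i+1,a_j}$. Orbits of real algebraic actions are locally closed, so $\mathbf M/S'$ maps homeomorphically onto this orbit \cite[Theorems 2.1.14 and 3.1.3]{Z}. Therefore $G_n$ tends to the identity coset in $\mathbf M/S'$. This proves $(*_i)$.

The elements of $\fs^{1,0}$ are symmetries. So $S^{1,0}$ preserves $H$ and each leaf of $\cF$. If the lemma failed for every $q$, with counterexamples $G_q$, the sequence $(\gr G_q)^{-1}G_q$ would contradict $(*_1)$.
\end{proof}

\section{Periods of the foliation $\cF$}
In this section we assume that $m\geq1$. For typical $x$ let
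\[
\Per(x)=\{k\in\ZZ^d:\ T_k\text{ maps each leaf of $\cF$ in $W^u(x)$ to itself}\}.
\]
We will show that this group is not always zero. The plan is as follows.
\begin{enumerate}
\item We compare a leaf of $\cF$ with its own return to a nearby disc. Their deviation cannot have an intermediate size, since it would then produce an additional symmetry; see Lemma \ref{le:gap}.

\smallskip
\item If the deviation is small on part of a ball, it is small on most of the ball; see Lemma \ref{le:sheet}. Together with the first step, this keeps the deviation small along every orbit. So an approximate period is an exact period; see Proposition \ref{pr:exact}.

\smallskip
\item The fastest direction and the pigeonhole principle supply an approximate period; see Proposition \ref{pr:exist}.
\end{enumerate}

\subsection{A continuation lemma for polynomial maps}
The point of the next lemma is that the constants do not depend on the coefficients of the maps.

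\begin{lemma}\label{le:sheet}
Given $c>0$ and a bound on degrees, there are $C,\tau_0>0$ with the following property. Let $F,\tilde F:\RR^u\to\RR^m$ be polynomial maps that satisfy the bound and are submersions on $B_2$. Put
\[
\Delta(z)=\dist\big(z,\tilde F^{-1}(F(z))\big).
\]
Suppose $0<\tau\leq\tau_0$, and $\Delta\leq\tau$ on a subset of $B_1$ of measure at least $c$. Then $\Delta\leq C\tau$ on $B_1$ outside a set of measure at most $c$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $F_n,\tilde F_n,\tau_n$ with $C=n$ and $\tau_n\to0$. We pass to subsequences freely.

\smallskip
\emph{\textbf{Step I: Reduction to $m=u$.}}
After normalization of their coefficients, the forms $d\tilde F_{n,1}\wedge\dots\wedge d\tilde F_{n,m}$ converge to a polynomial form $\omega\neq0$. Choose a linear map $\lambda:\RR^u\to\RR^{u-m}$ such that $\omega\wedge d\lambda_1\wedge\dots\wedge d\lambda_{u-m}\not\equiv0$ and all the maps $(F_n,\lambda)$, $(\tilde F_n,\lambda)$ are dominant. On compact sets where this $u$-form does not vanish, the fibers of $\tilde F_n$ are uniformly transverse to those of $\lambda$. There, a point of $\tilde F_n^{-1}(F_n(z))$ within $\tau_n$ of $z$ can be moved by $O(\tau_n)$ along its fiber until $\lambda$ takes the value $\lambda(z)$.

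We may therefore append $\lambda$ to both maps. After multiplying $\tau_n$ by a constant, we have dominant maps $F_n,\tilde F_n:\CC^u\to\CC^u$ with real coefficients, and $\Delta\leq\tau_n$ on a set $A_n\subset B_1$ of measure at least $c/2$.

\smallskip
\emph{\textbf{Step II: Complex solutions.}}
Consider the equation
\begin{align}\label{eq:branch}
\tilde F_n(z+\tau_nv)=F_n(z),\qquad z,v\in\CC^u.
\end{align}
By a dimension count, the $u$ components of $\tilde F_n$ and the $i$-th coordinate satisfy a nonzero polynomial relation $p_{n,i}$ of bounded degree. The polynomial $p_{n,i}(F_n(z),z_i+\tau_nv_i)$ vanishes on the solutions of \eqref{eq:branch}. It is nonzero because $F_n$ is dominant. Normalize it and pass to a limit $q_i(z,v_i)\neq0$. Let $a(z)$ be the product of the leading coefficients of the $q_i$ with respect to $v_i$.

The set $\{a\neq0\}\subset\CC^u$ is connected. Choose a compact connected subset $K$ of it that contains all of $B_1$ except for measure less than $c/4$. Let $T>1$ exceed the moduli of the roots of all $q_i(z,\cdot)$, $z\in K$. For large $n$ and $z\in K$, equation \eqref{eq:branch} has no solution on the boundary of the polydisc $\{|v_i|\leq T\}$. So the number of solutions inside, counted with multiplicity, is independent of $z\in K$. It is positive because $K$ meets $A_n$. Thus for every $z\in K$ there is $\tilde z\in\CC^u$ with
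\[
\tilde F_n(\tilde z)=F_n(z),\qquad |\tilde z-z|\leq\sqrt u\,T\tau_n.
\]

\smallskip
\emph{\textbf{Step III: The solutions are real.}}
We claim that each $z_0$ outside some hypersurface has a complex neighborhood on which $\tilde F_n$ is injective for all large $n$. Construct the polynomials $q_i$ as above for the equation $\tilde F_n(z+v)=\tilde F_n(z)$. Write $q_i=v_i^{e_i}q_i^\circ$ with $q_i^\circ(\cdot,0)\not\equiv0$, and suppose that $q_i^\circ(z_0,0)\neq0$ for all $i$. Then there is $\kappa>0$ such that all solutions with $|z-z_0|\leq\kappa$ and $|v|\leq\kappa$ tend to $v=0$ uniformly as $n\to\infty$.

Let $b_n(z)$ be the barycenter of the corresponding points $z+v$, counted with multiplicity. It is holomorphic in $z$, being a normalized trace under a finite holomorphic map. It tends uniformly to the identity. By Cauchy's estimates, $b_n$ is injective on the ball of radius $\kappa/4$ about $z_0$ for large $n$. Two points of this ball with the same image under $\tilde F_n$ determine the same set of points $z+v$. They have the same barycenter, so they coincide. This proves the claim.

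For real $z$, the complex conjugate of the point $\tilde z$ from Step II is also a solution. By the claim and compactness, for large $n$ the point $\tilde z$ is real for all $z\in B_1$ outside a set of measure $c/2$. This contradicts the choice of the sequence.
\end{proof}

\subsection{Deviation between nearby discs}
We now record the properties of $\pi_x$, $\zeta_x$ and $\Psi_x$ that survive along an arbitrary orbit.

\begin{definition}
Fix $K>0$ and a sequence $(C_k)$. A \emph{bridge of size $R$} at $p\in M$ consists of a vector $s\in E^s_L$ with $\norm{s}\leq R^{-1}$ and of smooth maps
\begin{gather*}
\pi:D\to\RR^m,\qquad \tilde\pi:\tilde D\to\RR^m,\qquad \zeta:D\times hD\to\RR^{2u-N},\\
\Theta:D\times hD\times\tilde D\times h\tilde D\to\RR^u,
\end{gather*}
where $D=D(p,\varrho)$ and $\tilde D=D(p+s,\varrho)$, such that:
\begin{enumerate}
\item $\zeta(y,hy)=0$ for all $y$, and $\Theta(y,hy,\tilde y,h\tilde y)=0$ whenever $\pi(y)=\tilde\pi(\tilde y)$;
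\item the four maps have $C^k$ norm at most $C_k$ for every $k$;
\item $d\pi$, $d\tilde\pi$, $d\zeta$ and $\partial_4\Theta$ have, at every point, right inverses of norm at most $R^K$.
\end{enumerate}
Here $hD$ and $h\tilde D$ carry the smooth structure of the leaves of $g$, and $\partial_i$ is the derivative in the $i$-th argument. The \emph{deviation} of the bridge at $y\in D$ is
\[
\dev(y)=\inf\{\dist_M(y,\tilde y):\ \tilde y\in\tilde D,\ \tilde\pi(\tilde y)=\pi(y)\}.
\]
\end{definition}

\begin{lemma}\label{le:gap}
There is $\epsilon\in(0,\frac18)$, depending only on $f$ and $g$, with the following property. Given $K$ and $(C_k)$, for every bridge of sufficiently large size $R$ there is no ball $B\subset D(p,\varrho/2)$ of radius $R^{-2\epsilon}$ on which
\begin{align}\label{eq:gap}
R^{-3/4}\leq\dev\leq R^{-1/4}.
\end{align}
\end{lemma}

\begin{proof}
Suppose there is a sequence of such bridges and balls with $R\to\infty$. Put $\sigma=R^{-2\epsilon}$. The number $\epsilon$ is chosen in Step I.

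\smallskip
\emph{\textbf{Step I: Coordinates borrowed from a typical leaf.}}
Fix a Lusin set $\Lambda$ and a typical point $x$ whose backward orbit visits $\Lambda$ with positive frequency. For large $R$ there is an integer $j\in[|\log\sigma|,2|\log\sigma|]$ with $x_j=f^{-j}x\in\Lambda$. Let $a$ be a large integer. Since $E^u_L$ is dense in $\TT^d$, there is $t_0\leq C|\log\sigma|$ such that $f^{t_0}(\frac12B)$ contains a point $f^{-aj}x_j+s_0$ with $s_0\in E^s_L$ and $|s_0|\leq1$. Put
\[
t=t_0+aj,\qquad p_1=x_j+L^{aj}s_0,\qquad \tilde p_1=p_1+L^ts.
\]
Then $D(p_1,\varrho)\subset f^tB$ and $D(\tilde p_1,\varrho)\subset f^t\tilde D$.

Let $\iota$ be the nearest point projection from $D(x_j,\varrho/4)$ to $D(p_1,\varrho)$. Let $\tilde\iota$ be $\iota$ followed by the projection to $D(\tilde p_1,\varrho)$. The map $\iota$ moves points by $O(e^{-\gamma aj})$, and $\dist(\iota,\tilde\iota)\leq R^{-1}$. On any fixed ball of $\VV$ define, for large $R$,
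\begin{align}\label{eq:beta}
\beta=(f^{-t}\iota\,\theta_{x_j})\circ P_x^{-j},\qquad
\tilde\beta=(f^{-t}\tilde\iota\,\theta_{x_j})\circ P_x^{-j}.
\end{align}
Define $\beta'$ and $\tilde\beta'$ in the same way from $g$ and the points $hx_j,hp_1,h\tilde p_1$.

We have $f^j\theta_{x_j}P_x^{-j}=\theta_x$, and the $C^2$ norm of $f^j$ on $M$ is at most $e^{Cj}$. So the $C^1$ distances from $f^{t+j}\beta$ and $f^{t+j}\tilde\beta$ to $\theta_x$ are at most
\[
e^{Cj}\big(e^{-\gamma aj}+R^{-1}\big)^{1/2}.
\]
The same holds for $g$. Fix $a$ so that $e^{Cj-\gamma aj/2}\to0$. Then $t+j\leq C\epsilon\log R$. Choose $\epsilon$ so small that each of the finitely many factors of the form $e^{C(t+j)}$ in this step is at most $R^{1/20}$. This choice does not involve $K$ or $(C_k)$.

The above $C^1$ distances now tend to zero. The four charts and their inverses are $R^{1/20}$-Lipschitz, and both $\dist(\beta,\tilde\beta)$ and $\dist(\beta',\tilde\beta')$ are at most $R^{-19/20}$. Put $H_R=\beta'^{-1}h\beta$ and $\tilde H_R=\tilde\beta'^{-1}h\tilde\beta$. By \eqref{eq:conj},
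\[
H_R=(g^{t+j}\beta')^{-1}\circ h\circ(f^{t+j}\beta),
\]
and similarly for $\tilde H_R$. Since $h$ is $C^1$ on $M$, on bounded sets we get
\begin{align}\label{eq:HR}
H_R,\tilde H_R\to H_x\ \text{ in }C^1,\qquad |H_R-\tilde H_R|\leq R^{-19/20}.
\end{align}
From now on $\pi,\tilde\pi,\zeta,\Theta$ denote the maps of the bridge written in these charts. By \eqref{eq:gap}, for $z\in B_1$,
\begin{align}\label{eq:gap2}
cR^{-4/5}\leq\dist\big(z,\ \tilde\pi^{-1}(\pi(z))\cap\overline{B_2}\big)\leq CR^{-1/5}.
\end{align}

\smallskip
\emph{\textbf{Step II: A semialgebraic field of $(r+1)$-planes.}}
The maps in parentheses in \eqref{eq:beta} have bounded derivatives of every order. The map $P_x^{-j}$ is a polynomial of bounded degree with coefficients at most $\sigma^{\chi_1/2}$. Hence, for any $b$, Taylor's theorem gives polynomial maps $\pi^\circ,\tilde\pi^\circ,\zeta^\circ,\Theta^\circ$ that differ from $\pi,\tilde\pi,\zeta,\Theta$ by $O(R^{-b})$ in $C^1$ on fixed balls. Their degrees are bounded independently of $R$.

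For both sets of maps, the right inverses in the definition of a bridge have norm at most $R^{K+1}$. By lifting paths, an equation satisfied up to an error $\xi$ can be solved exactly within distance $R^{K+1}\xi$. We write $\approx$ for equality up to $O(R^{-b+C(K+1)})$, with an absolute constant $C$. We fix $b$ so large that this is $O(R^{-2})$.

For $z\in B_1$ let $\nu(z)$ be a point of $\{\tilde\pi^\circ=\pi^\circ(z)\}\cap\overline{B_2}$ nearest to $z$, selected semialgebraically. The length of $\nu(z)-z$ satisfies the bounds \eqref{eq:gap2}. This vector is therefore nonzero and orthogonal to $\ker d\tilde\pi^\circ(\nu(z))$. Let $\Pi(z)$ be the orthogonal projection of $\VV$ onto the $(r+1)$-dimensional space
\[
\ker d\tilde\pi^\circ(\nu(z))\oplus\RR(\nu(z)-z).
\]
Consider the triples $(z,z',\tilde z')$, with $z\in B_1$ and $z',\tilde z'$ in a fixed large ball, such that
\begin{align}\label{eq:triples}
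\zeta^\circ(z,z')=0,\qquad \Theta^\circ(z,z',\nu(z),\tilde z')=0.
\end{align}
They form a semialgebraic set of bounded complexity. Its dimension is at most $N$, because $\zeta^\circ$ is a submersion and $\partial_4\Theta^\circ$ is invertible. To such a triple attach the endomorphism $\Xi$ of $\VV$ that vanishes on $\ker\Pi(z)$ and satisfies
\[
\Xi(\nu(z)-z)=\tilde z'-z',\qquad
\Xi=-(\partial_4\Theta^\circ)^{-1}\partial_3\Theta^\circ\ \text{ on }\ker d\tilde\pi^\circ(\nu(z)).
\]

We claim that for every $z_0\in B_{1/2}$ there is a triple with
\begin{align}\label{eq:tangent}
(z,z')=(z_0,H_xz_0)+o(1),\qquad \Xi=DH_x(z_0)\Pi(z)+o(1).
\end{align}
Since $\zeta(z_0,H_Rz_0)=0$, there is a zero $(z,z')\approx(z_0,H_Rz_0)$ of $\zeta^\circ$. Then $z'\approx H_Rz$. Choose $\tilde z\approx\nu(z)$ with $\tilde\pi(\tilde z)=\pi(z)$. Then
\begin{align}\label{eq:theta}
\Theta(z,H_Rz,\tilde z,\tilde H_R\tilde z)=0,
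\end{align}
so \eqref{eq:triples} has a solution $\tilde z'\approx\tilde H_R\tilde z$. By \eqref{eq:HR} and \eqref{eq:gap2},
\begin{align*}
\tilde z'-z'&=H_R(\nu(z))-H_R(z)+O(R^{-19/20})\\
&=DH_x(z_0)(\nu(z)-z)+o(|\nu(z)-z|).
\end{align*}
Next, differentiate \eqref{eq:theta} as $\tilde z$ moves in its fiber. This gives $D\tilde H_R(\tilde z)=-(\partial_4\Theta)^{-1}\partial_3\Theta$ on $\ker d\tilde\pi(\tilde z)$. Passing to the polynomial maps changes this operator and this kernel by $O(R^{-2})$. The claim follows from \eqref{eq:HR}.

\smallskip
\emph{\textbf{Step III: An additional symmetry.}}
Let $A_R$ be the closure of the set of quadruples $(z,z',\Pi(z),\Xi)$ obtained above with $\norm{\Xi}\leq1+\sup_{B_1}\norm{DH_x}$. Let $A_R^0$ be the closure of the graph of $\Pi$. Along a subsequence these sets have Hausdorff limits $A$ and $A^0$. By (S3), the limits are semialgebraic, with $\dim A\leq N$ and $\dim A^0\leq u$. By \eqref{eq:tangent}, for each $z\in B_{1/2}$ there is a projection $\Pi$ of rank $r+1$ with
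\begin{align}\label{eq:limit}
(z,\Pi)\in A^0,\qquad (z,H_xz,\Pi,DH_x(z)\Pi)\in A.
\end{align}

Apply (S4) to $A^0$ over $\VV$, and to the part of $A$ over the $N$-dimensional manifold $Z=\{\zeta_x=0\}$. By Lemma \ref{le:hull}(1), there is a small ball of points $z\in B_{1/2}$ for which $z$ and $(z,H_xz)$ avoid the exceptional sets. Over this ball, and over a neighborhood in $Z$ of its lift to $\Gamma_x$, the sets $A^0$ and $A$ consist of finitely many smooth branches. For each pair of branches, the set of $z$ at which they realize \eqref{eq:limit} is closed. One of these sets has nonempty interior.

On this open set we have a smooth projection $\Pi(z)$ of rank $r+1$, and a smooth map $\Xi(z,z')$ on an open subset of $Z$, with $\Xi(z,H_xz)=DH_x(z)\Pi(z)$. Extend $\Xi$ smoothly to an open subset of $\XX$. For every $w\in\VV$, the field $(\Pi(z)w,\,\Xi(z,z')w)$ is a symmetry. The first components span $r+1$ dimensions. This contradicts Lemma \ref{le:sym}(1).
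\end{proof}

\begin{corollary}\label{cor:improve}
Given $K$, $(C_k)$ and $c_0>0$, the following holds for every bridge of sufficiently large size $R$. If $\dev\leq R^{-1/2}$ on a proportion at least $c_0$ of $D(p,R^{-\epsilon})$, then $\dev\leq R^{-2/3}$ on a proportion at least $1-c_0$ of it.
\end{corollary}

\begin{proof}
Put $\sigma=R^{-\epsilon}$. For $z\in B_2$ let $y(z)=\exp_p(\sigma z)$, using the exponential map of the leaf. Let $\tilde y(z)$ be the nearest point of $\tilde D$ to $y(z)$. Let $F$ and $\tilde F$ be the Taylor polynomials of $\pi\circ y$ and $\tilde\pi\circ\tilde y$, of a fixed order that is large in terms of $K/\epsilon$. They are submersions on $B_2$, and passing to them moves the fibers by $O(R^{-2})$. So, with $\Delta$ as in Lemma \ref{le:sheet}, we have on $B_1$
\[
\dev\circ\, y\leq C(\sigma\Delta+R^{-1}),\qquad \sigma\Delta\leq C(\dev\circ\, y+R^{-1}),
\]
whenever $\dev\circ\, y$ or $\sigma\Delta$ is at most $R^{-1/4}$.

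Lemma \ref{le:sheet} gives $\sigma\Delta\leq CR^{-1/2}$ outside a proportion $c_0/3$ of $B_1$. The set
\[
\{z\in B_1:\ R^{-7/10}\leq\sigma\Delta(z)\leq R^{-1/3}\}
\]
has bounded complexity, and \eqref{eq:gap} holds on its image under $y$. By Lemma \ref{le:gap} and (S2), its measure tends to zero as $R\to\infty$. Hence $\dev\leq CR^{-7/10}\leq R^{-2/3}$ outside a proportion $c_0$.
\end{proof}

\subsection{From approximate periods to periods}
Fix a Lusin set $\Lambda$ on which $\zeta_x$, $\pi_x$ and $\Psi_x$ also depend continuously on $x$ in $C^\infty_{\mathrm{loc}}$.

\begin{proposition}\label{pr:exact}
There is $\eta\in(0,\frac12)$ with the following property. Let $y,\tilde y\in\Lambda$, where $\tilde y=y+v$, $v\in E^u_L$, and $|v-k|\leq\eta$ for some $k\in\ZZ^d$. Suppose $Q,Q'\in\cS$ are $\eta$-close to the identity, $H_{\tilde y}=Q'H_yQ^{-1}$, and $\theta_{\tilde y}Q\theta_y^{-1}$ preserves each leaf of $\cF$. Then $k\in\Per(y)$.
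\end{proposition}

\begin{proof}
Let $W=W^u(y)$, $T=T_k$ and $s=-k^s$. Define $\pi=\tilde\pi=\pi_y\circ\theta_y^{-1}$ on $W$, and $\zeta=\zeta_y\circ(\theta_y\times\theta_y')^{-1}$ on $W\times hW$. Put
\[
\Theta(p,p',\tilde p,\tilde p')=(\theta'_{\tilde y}Q')^{-1}\tilde p'-\Psi_y\big(\theta_y^{-1}p,\ \theta_y'^{-1}p',\ (\theta_{\tilde y}Q)^{-1}\tilde p\big).
\]
By hypothesis we also have $\tilde\pi=\pi_y\circ(\theta_{\tilde y}Q)^{-1}$. Hence these maps satisfy condition (1) in the definition of a bridge.

Let $R_0$ be large and put $R_n=R_0e^{\gamma n}$. For small $\eta$ we have $\norm{L^ns}\leq R_n^{-1}$ for all $n\geq0$. For $p\in W$, compose the four maps with $f^{-n}$ and $g^{-n}$, and restrict them to the discs at $f^np$ and at $f^nTp=f^np+L^ns$. Their $C^k$ norms stay bounded, and the norms of the right inverses grow at most like $e^{Cn}$. So there is $K$ such that:
\begin{itemize}
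\item for $p=y$ and all $n\geq0$ we get bridges of size $R_n$, with $(C_k)$ depending only on $\Lambda$, provided $R_0$ is large;
\item for $p$ in any compact subset of $W$ and all large $n$ we get bridges of size $R_n$, with common bounds $(C_k)$.
\end{itemize}
For the first item we use the second formula for $\tilde\pi$, and the fact that $Ty$ is close to $\tilde y$ in $W$.

Let $\dev_n$ be the deviation of such a bridge. Call $(p,n)$ \emph{good} if $\dev_n\leq R_n^{-2/3}$ on a proportion at least $1-c_0$ of $D(f^np,R_n^{-\epsilon})$. If $c_0$ is a small constant and $R_n$ is large in terms of the bounds, Corollary \ref{cor:improve} gives two rules.
\begin{enumerate}
\item[(a)] If $(p,n)$ is good, then so is $(p,n+1)$. Indeed, the preimage under $f$ of $D(f^{n+1}p,R_{n+1}^{-\epsilon})$ fills a definite proportion of $D(f^np,R_n^{-\epsilon})$. Moreover, one iteration turns the bound $R_n^{-2/3}$ into $CR_n^{-2/3}\leq R_{n+1}^{-1/2}$.
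\item[(b)] If $(p,n)$ is good and $f^np^*\in D(f^np,\frac12R_n^{-\epsilon})$, then $(p^*,n)$ is good. Indeed, the two balls overlap in a definite proportion.
\end{enumerate}

Fix $R_0$, depending on $\Lambda$, so that (a) holds at $y$ for all $n\geq0$. For $p\in D(y,R_0^{-\epsilon})$, the point $\theta_{\tilde y}Q\theta_y^{-1}p$ lies on the same leaf of $\cF$ as $p$. If $\eta$ is small, it lies in $D(Ty,\varrho)$ and within $R_0^{-2/3}$ of $p$ in $M$, by continuity of the charts on $\Lambda$. So $(y,0)$ is good. By (a), $(y,n)$ is good for all $n$.

Now let $p\in W$, and join it to $y$ by a path in $W$. For large $n$, rule (b) applies along the image of this path under $f^n$. So $(p,n)$ is good. Hence there are points
\[
p_n\in f^{-n}D(f^np,\varrho),\qquad \tilde p_n\in f^{-n}D(f^nTp,\varrho)
\]
with $\pi(p_n)=\pi(\tilde p_n)$. In $W$ we have $p_n\to p$ and $\tilde p_n\to Tp$. Therefore $\pi(Tp)=\pi(p)$.
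\end{proof}

\subsection{Existence of a period}
\begin{proposition}\label{pr:exist}
The set of points $y$ with $\Per(y)\neq0$ has positive measure.
\end{proposition}

\begin{proof}
The group $\Per(y)$ depends only on the leaf of $y$, and $\Per(fy)=L\Per(y)$. It is therefore enough to find, for almost every $x$, a nonzero period on some leaf $W^u(f^nx)$.

Let $\eta$ be as in Proposition \ref{pr:exact}. Choose $q$ and a Lusin set $\Lambda'\subset\Lambda$ such that Lemma \ref{le:orbit} holds with these $\eta$ and $q$ at every point of $\Lambda'$. We may assume that typical orbits visit $\Lambda'$ with frequency $\mu(\Lambda')$.

Let $x$ be typical. By Fubini's theorem we may assume that $x_w=\theta_x(w)$ is typical for almost every $w\in V_\ell$. Put
\[
G_{w,n}=\Big(\theta_{f^nx_w}^{-1}f^n\theta_x(\,\cdot+w),\ \ \theta_{f^nx_w}'^{-1}g^n\theta'_x(\,\cdot+J_xw)\Big)\in\cS^2.
\]
This pair fixes the origin. By Lemma \ref{le:top},
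\[
H_{f^nx_w}=G_{w,n}\cdot H_x.
\]
The matrix $\delta_{-n}\gr G_{w,n}$ and its inverse grow subexponentially in $n$.

Fix a small $\varepsilon>0$. By dominated convergence, there is $c>0$ with the following property for infinitely many $n$. The set of $w$ in the unit ball of $V_\ell$ for which
\begin{align}\label{eq:many}
f^nx_w\in\Lambda',\qquad \norm{(\delta_{-n}\gr G_{w,n})^{\pm1}}\leq e^{\varepsilon n}
\end{align}
has measure at least $c$. Write $f^nx_w=f^nx+v_w$ with $v_w\in E^u_L$. If $|v_w-v_{\tilde w}|\leq1$, then $|w-\tilde w|\leq Ce^{-\gamma n}$. So there are at least $ce^{\gamma n}$ values of $w$ that satisfy \eqref{eq:many} and whose vectors $v_w$ are $1$-separated.

The matrices allowed in \eqref{eq:many} can be covered by $C_qe^{C\varepsilon n}$ sets, in each of which $|\tilde AA^{-1}-I|\leq1/q$ for any two elements $A,\tilde A$. The constant in the exponent depends only on $u$. Take $\varepsilon<\gamma/C$. Also cover $\Lambda'$ by finitely many sets of small diameter. For large $n$, two of our values $w,\tilde w$ fall into the same member of each cover.

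Put $y=f^nx_w$, $\tilde y=f^nx_{\tilde w}$ and $G=(Q,Q')=G_{\tilde w,n}G_{w,n}^{-1}$. Then $G$ fixes the origin, $G\cdot H_y=H_{\tilde y}$, and $|\gr G-I|\leq1/q$. If the diameters are small enough, then $|H_{\tilde y}-H_y|\leq1/q$ on $B_q$, and $v=v_{\tilde w}-v_w$ lies within $\eta$ of some $k\in\ZZ^d$. Since $|v|\geq1$, we have $k\neq0$.

In the chart $f^n\theta_x$, the map $\theta_{\tilde y}Q\theta_y^{-1}$ is the translation by $\tilde w-w\in V_\ell$. So it preserves each leaf of $\cF$. Write $G=G_1G_2$ as in Lemma \ref{le:orbit}. Then $G_1$ satisfies the hypotheses of Proposition \ref{pr:exact}, and $k\in\Per(y)$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}
\textbf{Smoothness on a typical leaf.}
Suppose that $m\geq1$. The measurable map $\Per$ takes values in the countable set of subgroups of $\ZZ^d$, and $\Per(fx)=L\Per(x)$. A value taken with positive probability has a finite orbit under $L$. So the set where it is taken is invariant under a power of $f$. Since $\mu$ is mixing, this set has full measure. Hence $\Per$ is almost everywhere equal to a single $L$-invariant subgroup.

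By Proposition \ref{pr:exist} this subgroup is nonzero. Since the characteristic polynomial of $L$ is irreducible, it has finite index in $\ZZ^d$. Its projection to $E^u_L$ is therefore dense. So every leaf of $\cF$ is dense in its unstable leaf. This is impossible for a fiber of a submersion to $\RR^m$.

Thus $m=0$. By Lemma \ref{le:sym}(3), $h$ is smooth on a typical unstable leaf.

\medskip
\textbf{Uniform estimates.}
Let $D$ be a disc in such a leaf, and let $\Omega_n$ be the leafwise $\varrho$-neighborhood of $f^nD$. Then $f^{-1}\Omega_{n+1}\subset\Omega_n$. Fix $k\geq3$ so large that $\norm{Dg}e^{-k\gamma}\leq\frac12$. Let $a_n<\infty$ be the supremum over $\Omega_n$ of the norm of the $k$-th leafwise derivative of $h$.

The first derivative of $h$ is bounded on $M$, and $\Omega_n$ is a union of discs of radius $\varrho$. By interpolation, the $j$-th derivative on $\Omega_n$ is at most $C(1+a_n)^{(j-1)/(k-1)}$ for $1\leq j\leq k$.

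Differentiate $h=g\circ h\circ f^{-1}$ along the leaf $k$ times. One term contains the $k$-th derivative of $h$, and it is at most $a_n/2$. Every other term is bounded by a constant times a product of derivatives of $h$ of orders $j_i<k$ with $\sum j_i\leq k$. For such a term $\sum(j_i-1)\leq k-2$. Therefore
\[
a_{n+1}\leq\tfrac12a_n+C(1+a_n)^{\frac{k-2}{k-1}},
\]
and the sequence $a_n$ is bounded.

The union of the sets $f^nD$ is dense in $M$, and unstable discs depend continuously on their centers in the $C^\infty$ topology. Since $k$ is arbitrarily large, the Arzel\`a--Ascoli theorem shows that $h$ is uniformly smooth along $W^u$.

\medskip
\textbf{Conclusion.}
The same argument, applied to $f^{-1}$, $g^{-1}$ and $L^{-1}$, shows that $h$ is uniformly smooth along $W^s$. By Theorem \ref{th:journe}, $h$ is smooth. Its derivative is invertible, so it is a $C^\infty$ diffeomorphism. \qed

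\section{Proof of Corollaries \ref{cor:codim} and \ref{cor:cent}}\label{sec:cor}
By the theorem of Franks and Newhouse \cite{Fr}, \cite{N}, an Anosov diffeomorphism of codimension one is topologically conjugate to a hyperbolic toral automorphism $L$ of codimension one. Every monic irreducible factor of the characteristic polynomial of $L$ has constant term $\pm1$. So it has roots both inside and outside the unit circle. One of these two regions contains only one eigenvalue of $L$, counted with multiplicity. Hence there is only one factor, and Theorem \ref{th:main} gives Corollary \ref{cor:codim}.

Corollary \ref{cor:cent} is the case $g=f$ of Theorem \ref{th:main}. \qed

\end{document}
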